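\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\def\no{\noindent}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}

\newcommand{\ra}{\rightarrow}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\qed}{\hfill$\square$\par\medskip}
\newcommand{\proof}{\no{\em Proof.\ }}

\begin{document}

\title{Sharp thresholds for separated nets and Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact rate of equidistribution which forces a separated net in $\R^d$ to be biLipschitz equivalent to the integer lattice, and the exact moduli of continuity which force a positive function to be the Jacobian of a biLipschitz, or of a $C^1$, map. In both problems the condition is summability along the factorials, which is strictly weaker than Dini's condition. We also show that every separated net can be matched with the lattice with polylogarithmic distortion. This disproves a conjecture of Dymond and Kalu\v{z}a.
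\end{abstract}

\section{Introduction}

A {\em separated net} in $\R^d$ is a set $X$ whose points are at mutual distances bounded away from zero, and which comes within a bounded distance of every point of $\R^d$. Throughout, $d\geq2$. Answering a question of Gromov \cite{Gromov}, Burago and Kleiner \cite{BK1} and McMullen \cite{McMullen} found separated nets which are not biLipschitz equivalent to $\Z^d$. Their examples come from positive functions which are not Jacobians of biLipschitz maps, and in \cite{BK1} the function is continuous. It is natural to ask how regular such examples can be, and how far from biLipschitz a matching with $\Z^d$ can be forced to be.

For a net $X$ and a number $\nu>0$, which will be its density, put
$$\Delta_X(R)=\sup_{x\in\R^d}\left|\frac{\#\big(X\cap(x+[0,R)^d)\big)}{R^d}-\nu\right|.$$
If $\sum_n\Delta_X(2^n)<\infty$, then $X$ is biLipschitz equivalent to $\Z^d$; this is proved in \cite{BK2} for $d=2$ and in \cite{ACG} in general. The condition $\Delta_X(R)\ra0$ does not suffice, see \cite[Remark 1.5]{BK2} and \cite{CN,Haynes}. A recent survey is \cite{SS}. Our first theorem closes the gap. By a {\em modulus} we mean a continuous, increasing, concave function $\om:[0,\infty)\ra[0,\infty)$ which vanishes exactly at $0$.

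\begin{theorem}
\label{T1}
{\rm (a)} If $\sum_n\Delta_X(n!)<\infty$, then the separated net $X$ is biLipschitz equivalent to $\Z^d$.

{\rm (b)} If $\om$ is a modulus with $\sum_n\om(1/n!)=\infty$, then there is a separated net $X\subset\R^d$ with $\Delta_X(R)=O(\om(1/R))$ which is not biLipschitz equivalent to $\Z^d$.
\end{theorem}

The same series governs the equation $\Jac f:=\det Df=\rho$.

\begin{theorem}
\label{T2}
Let $\om$ be a modulus and $I=[0,1]$.

{\rm (a)} If $\sum_n\om(1/n!)<\infty$, then for every $\rho:I^d\ra(0,\infty)$ with $|\rho(x)-\rho(y)|=O(\om(|x-y|))$ there is a $C^1$ diffeomorphism $f$ of $\R^d$ with $\Jac f=\rho$ on $I^d$.

{\rm (b)} If $\sum_n\om(1/n!)=\infty$, then for every $c>0$ there is $\rho:I^d\ra[1,1+c]$ with $|\rho(x)-\rho(y)|\leq\om(|x-y|)$ such that no Lipschitz map $f:I^d\ra\R^d$ satisfies $\Jac f=\rho$ a.e.
\end{theorem}

We turn to the second question. Let $B(R)$ be the closed ball of radius $R$ about $0$. A map $g$ defined on a subset of $\R^d$ is {\em $\om$-homogeneous} if there is a $C$ such that
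$$|g(x)-g(y)|\leq CR\,\om(|x-y|/R)$$
for all $R>0$ and all $x,y\in B(R)$ in its domain. A net is {\em $\om$-regular} if it has a bijection $g$ onto $\Z^d$ with $g$ and $g^{-1}$ both $\om$-homogeneous. We apply these terms to the functions
$$\om_\alpha(t)=t\log^\alpha(e+1/t).$$
McMullen \cite{McMullen} showed that each net is $t^\beta$-regular for some $\beta>0$ depending on the net. Dymond and Kalu\v{z}a \cite{DK} found a net which is not $\om_{\alpha_0}$-regular, for a certain $\alpha_0(d)>0$. They conjectured that nets which are not $\om$-regular exist exactly when $\om(t)=o(t^\beta)$ for all $\beta<1$. This turns out to be false. For a bijection $g:X\ra\Z^d$, let $L_g(R)$ be the larger of the Lipschitz constants of $g$ on $X\cap B(R)$ and of $g^{-1}$ on $\Z^d\cap B(R)$.

\begin{theorem}
\label{T3}
{\rm (a)} Every separated net in $\R^d$ is $\om_{72}$-regular. In particular it has a bijection $g$ onto $\Z^d$ with $L_g(R)=O(\log^{72}R)$.

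{\rm (b)} There is a separated net $X\subset\R^d$ such that every bijection $g:X\ra\Z^d$ satisfies
$$\limsup_{R\ra\infty}L_g(R)\left(\frac{\log\log R}{\log R}\right)^{1/d}>0.$$
In particular $X$ is not $\om_\alpha$-regular for any $\alpha<1/d$.
\end{theorem}

\no
{\bf Remarks}

1. The series $\sum\om(1/n!)$ converges exactly when $\int_0\frac{\om(t)\,dt}{t\log\log(1/t)}$ does. For $\om(t)=(\log\frac1t)^{-1}(\log\log\frac1t)^{-\beta}$ near $0$, this happens if and only if $\beta>0$, whereas Dini's condition $\sum\om(2^{-n})<\infty$ requires $\beta>1$.

2. Whether $\sum_n\om((n!)^{-p})$ converges does not depend on $p>0$. This follows from monotonicity and the inequality $(kn)!\geq(n!)^k$, and will be used freely.

3. Theorems \ref{T1} and \ref{T2} are sharp. Theorem \ref{T3} shows that the threshold lies on the scale of powers of the logarithm, but we have not determined the best exponent, which lies between $1/d$ and $72$.

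\medskip
Dacorogna and Moser \cite{DM} solved the Jacobian equation for H\"older data and asked whether continuous data admit $C^1$ solutions. After the negative answer in \cite{BK1}, Theorem \ref{T2} says precisely how much continuity is needed. For the linearized equation, $C^1$ solutions are obtained under Dini's condition in \cite{BL}. For bounded data, H\"older solutions were constructed in \cite{RY,McMullen}; Theorem \ref{T4} below gives solutions with modulus $\om_{72}$. Nonexistence results for maps which need not be injective appear in \cite{DKK,Takac,Suragan}, so the new point in Theorem \ref{T2}(b) is the modulus.

\bigskip
\centerline{\large Overview of the proofs}
\smallskip

{\em The counterexamples.} The scheme is that of \cite{BK1}: if the Jacobian oscillates along a stretched segment, then some much shorter segment is stretched more. What matters here is the rate. If the segment points in a direction of almost maximal stretching, then both the first row and the first column of $Df$ are under control, and an oscillation of amplitude $c$ increases the stretching by an amount {\em linear} in $c$. We therefore place segments in all directions. The $n$-th round uses up a ratio of scales which is a fixed power of $n$, and this produces the factorials.

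{\em Theorems \ref{T1}(a) and \ref{T2}(a).} We correct the Jacobian by Moser's flow method \cite{Moser}, treating a whole range of scales, of ratio $K$, in one step. If the density oscillates by $c$ in this range, the correction changes the derivative by $O(cK)$. However, the divergence equation is underdetermined, and we can make this change pointwise almost orthogonal to the sum of the earlier changes. The large terms $cK$ then add up in squares, and we can afford $K=n^{1/3}$ at the $n$-th step. The use of pointwise orthogonality to keep a sum bounded goes back to Nash \cite{Nash} and Uchiyama \cite{Uchiyama}.

{\em Theorem \ref{T3}(a).} After a random biLipschitz shear, the averages of a bounded density over long, thin, vertical boxes hardly change when a box is moved sideways by its width. The flow which smooths the density with kernels of this shape is then almost vertical. Its derivative is almost triangular with bounded diagonal, so it grows polynomially, instead of exponentially, in the number of scales.

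Section 2 relates nets to Jacobians. The three counterexamples are built in Section 3. Theorems \ref{T2}(a) and \ref{T1}(a) are proved in Section 4, and Theorem \ref{T3}(a) in Section 5.

\section{Reduction from nets to Jacobians}

We write $|E|$ for Lebesgue measure, $N_t(E)$ for the closed $t$-neighborhood of $E$, $|M|$ for the operator norm of a matrix, and $I$ for the identity matrix. We fix a smooth radial probability density $\eta$ supported in $B(1)$, and put $\eta_r(x)=r^{-d}\eta(x/r)$. A map $f$ {\em pushes $\si$ to $\si'$} if $f_*(\si\,dx)=\si'dx$. For an orientation preserving diffeomorphism this means $\si'(f)\Jac f=\si$. The letter $C$ denotes constants which may change from line to line. Unless we say otherwise, they depend only on $d$ and on the upper and lower bounds for the densities involved.

The first lemma is a variant of the marriage argument of \cite{McMullen,BK2}.

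\begin{lemma}
\label{match}
Let $X$ be a separated net and $\kappa$ a compactly supported probability density. Suppose that a homeomorphism $f$ of $\R^d$ pushes $\sum_{x\in X}\kappa(\cdot-x)$ to $1$. Then there is a bijection $g:X\ra\Z^d$ such that for each $x\in X$ some $x'\in x+\supp\kappa$ satisfies $|f(x')-g(x)|\leq\sqrt d$. If $f$ is biLipschitz, so is $g$.
\end{lemma}

\proof
For $x\in X$ and $z\in\Z^d$, let $p(x,z)$ be the integral of $\kappa(\cdot-x)$ over $f^{-1}(z+[0,1)^d)$. Each row and each column of $p$ has finitely many nonzero entries, with sum $1$. So the bipartite graph $\{p>0\}$ is locally finite, and any finite set of vertices on either side has at least as many neighbors as elements. By Hall's theorem the graph has a perfect matching $g$. If $f$ is biLipschitz then $g-f$ is bounded on $X$, and $g$ is biLipschitz because $X$ and $\Z^d$ are separated.
\qed

In the other direction, let $\rho:\R^d\ra[\frac34,\frac54]$ be measurable. Cut each row $\R\times(z+[0,1)^{d-1})$, $z\in\Z^{d-1}$, into consecutive boxes on which $\rho$ has integral $1$. The centers of these boxes form a separated net $X(\rho)$. For cubes $Q$ of side $R\geq1$ and compactly supported Lipschitz functions $\psi$, we have
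\begin{gather}
\label{count}
\Big|\#(X(\rho)\cap Q)-\int_Q\rho\Big|\leq CR^{d-1},\\
\label{riemann}
\Big|\sum_{x\in X(\rho)}\psi(x)-\int\psi\rho\Big|\leq C\Lip(\psi)\,|N_C(\supp\psi)|.
\end{gather}

\begin{lemma}
\label{weak}
Let $g:X(\rho)\ra\Z^d$ be a bijection with $L_g(R)=O(\log R)$. Then there is a map $f:\R^d\ra\R^d$ with the following property for all large $R$. Put $L=C(1+L_g(R^2))$ and $\lambda=CL^{d+2}$. Then $f$ is $L$-Lipschitz on $B(R)$, and every Lipschitz function $\psi$ supported in $B(R)$ satisfies
\begin{equation}
\label{wj}
\Big|\int\psi\,(\Jac f-\rho)\Big|\leq\lambda\Lip(\psi)\,|N_\lambda(\supp\psi)|.
\end{equation}
\end{lemma}

\proof
Write $X=X(\rho)$. Let $f=\sum_{x\in X}\theta_x\,g(x)$, where $\{\theta_x\}$ is a uniformly Lipschitz partition of unity with $\supp\theta_x\subset x+B(C)$. Define $\tilde f$ from $g^{-1}$ in the same way. On $B(R)$, the Lipschitz constants of $f$ and $\tilde f$, and their distances from $g$ and $g^{-1}$, are at most $CL_g(R+C)$. Hence, as $y\ra\infty$,
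$$|f(y)|+|\tilde f(y)|=O(|y|\log|y|),\qquad |\tilde f(f(y))-y|+|f(\tilde f(y))-y|=O(\log^2|y|).$$
So $f$ and $\tilde f$ are proper, and $\tilde f\circ f$ is properly homotopic to the identity. Therefore $\deg f=\pm1$, and after composing $g$ with a reflection we may assume $\deg f=1$. The degree formula gives
$$\int\psi(\tilde f(f(y)))\Jac f(y)\,dy=\int\psi(\tilde f(y))\,dy.$$

Let $R$ be large. The integrand on the left vanishes off $B(2R)$, and $|\tilde f\circ f-\id|\leq CL^2$ on $B(2R)$. So the left side differs from $\int\psi\Jac f$ by at most $CL^{d+2}\Lip(\psi)|N_{CL^2}(\supp\psi)|$.

On the right, compare the integral over $z+[0,1)^d$ with $\psi(g^{-1}(z))$. Both vanish unless $|z|\leq R^2/4$. In that case $|\tilde f-g^{-1}(z)|\leq L$ on the cube, so they differ by at most $L\Lip(\psi)$, and both vanish unless $g^{-1}(z)\in N_L(\supp\psi)$. Thus the right side differs from $\sum_X\psi$ by at most $CL\Lip(\psi)|N_{CL}(\supp\psi)|$. Now apply (\ref{riemann}).
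\qed

\section{Construction of functions which are not Jacobians}

All three counterexamples come from the following lemma.

\begin{lemma}
\label{ML}
Let $\ell_1>0$, and let $\eps_1,\eps_2,\dots$ be reciprocals of positive integers with $\sum\eps_k\leq\frac1{100}$. Put $\ell_{k+1}=\eps_k^9\ell_k$ and $w_k=\eps_k^6\ell_k$. There are functions $\gamma_k:\R^d\ra[-1,1]$, supported in $B(2\ell_1)$, with the following properties.

{\rm (i)} At each point at most one $\gamma_k$ is nonzero, and $\Lip(\gamma_k)\leq C/w_{k+1}$.

{\rm (ii)} Each $\gamma_k$ is a finite sum of functions of integral zero whose supports have diameter at most $3w_k$, and no two of which are nonzero at the same point.

{\rm (iii)} Let $\rho=1+\sum c_k\gamma_k$, where $0\leq c_k\leq\frac14$. Let $f:B(2\ell_1)\ra\R^d$ be $L$-Lipschitz, $L\geq1$. Suppose that for some $m$ and some $0\leq\lambda\leq\ell_{m+1}$, inequality (\ref{wj}) holds for all Lipschitz $\psi$ supported in $B(2\ell_1)$. Then
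$$c_1+\dots+c_m\leq CL^d.$$
\end{lemma}

We begin with the estimate for a single segment. Let $\ell>0$, let $1/\eps$ be an integer, and put $w=\eps^6\ell$, $h=\eps^7\ell$. A {\em tube} is a set which, in suitable orthonormal coordinates $x=(x_1,x')$, has the form
$$T=\{0\leq x_1\leq\ell,\ |x'|\leq w\}.$$
Its {\em axis} is the segment from $0$ to $\ell e_1$. We put
$$\psi_T(x)=\sin(2\pi x_1/h)\,(1-|x'|/w)$$
on $T$, and $\psi_T=0$ elsewhere. Thus $\Lip(\psi_T)\leq C/h$, $\int\psi_T=0$, and $\int\psi_T^2\geq|T|/C$.

\begin{lemma}
\label{stretch}
Let $F:\R^d\ra\R^d$ be smooth and $L$-Lipschitz. Put $A=|F(\ell e_1)-F(0)|/\ell$ and $A'=\sup_T|DF|$. Then
$$\frac1{|T|}\Big|\int\psi_T\Jac F\Big|\leq CL^{d-1}(A'-A)+C\eps L^d.$$
\end{lemma}

\proof
Rotate the target so that $F(\ell e_1)-F(0)=A\ell e_1$. Write $F=(F_1,F')$ and let $\nabla'$ denote differentiation in $x'$. The function $\delta=A'-\partial_1F_1$ is nonnegative on $T$. On each segment of length $\ell$ in $T$ parallel to the axis, the mean of $\partial_1F_1$ is at least $A-2Lw/\ell$. Therefore
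\begin{equation}
\label{deficit}
\frac1{|T|}\int_T\delta\leq A'-A+2\eps L.
\end{equation}
The first row and the first column of $DF$ have length at most $A'$. So $|\nabla'F_1|^2$ and $|\partial_1F'|^2$ are both at most $A'^2-(\partial_1F_1)^2\leq2L\delta$. Expanding the determinant, with $J=\det\nabla'F'$, we get
\begin{equation}
\label{expand}
\Jac F=\partial_1F_1\,J+O\big(L^{d-2}|\nabla'F_1|\,|\partial_1F'|\big)=A'J+O(L^{d-1}\delta).
\end{equation}
Let $j(t)=\int_{|x'|\leq w}(1-|x'|/w)J(t,x')\,dx'$. By Piola's identity, $\partial_1J$ is the divergence in $x'$ of $(\operatorname{cof}\nabla'F')^T\partial_1F'$. Integrating by parts in $x'$ gives $|j'|\leq CL^{d-1}w^{d-2}$. Integrating by parts in $t$ then gives
$$\Big|\int\psi_TJ\Big|=\Big|\int_0^\ell\sin(2\pi t/h)j(t)\,dt\Big|\leq Ch\ell L^{d-1}w^{d-2}\leq C\eps L^{d-1}|T|.$$
Together with (\ref{deficit}) and (\ref{expand}), this proves the lemma.
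\qed

\no{\em Proof of Lemma \ref{ML}.}
Put $h_k=\eps_k^7\ell_k$ and $r_k=\eps_k^8\ell_k$. We construct compact sets $E_k$, starting with $E_1=\{0\}$, and finite ordered families of {\em tubes of level $k$}, with parameters $\ell_k,\eps_k$. When $k$ is fixed we omit it from $\ell,\eps,w,h,r$.

Given $E_k$, choose a maximal $\eps\ell$-separated set $P\subset E_k$ and a maximal $\eps$-separated set $V$ of unit vectors. For each $(p,v)\in P\times V$ there will be one tube, with axis from $p+\xi$ to $p+\xi+\ell v$, where $\xi\in B(\eps\ell)$ depends on $(p,v)$. However the vectors $\xi$ are chosen, a ball $B$ of radius $3\ell$ meets at most $C\eps^{1-2d}$ of the sets $N_{2w}(T)$. Hence
\begin{equation}
\label{sparse}
\Big|B\cap\bigcup_TN_{2w}(T)\Big|\leq C\eps^{1-2d}\ell w^{d-1}=C\eps^{4d-5}\ell^d.
\end{equation}
We choose the tubes one at a time. Let $U_T$ be the union of the sets $N_{2w}(T')$ over the tubes $T'$ of level $k$ chosen before $T$. By (\ref{sparse}) and Fubini's theorem, the mean of $|T\cap U_T|$ over $\xi\in B(\eps\ell)$ is at most $C\eps^{3d-5}|T|$. So we may choose $\xi$ with
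\begin{equation}
\label{cross}
|T\cap U_T|\leq C\eps|T|.
\end{equation}
Let $E_{k+1}$ be the closed $r_k$-neighborhood of the union of the tubes of level $k$.

The tubes of level $k+1$ lie within $r_k+2\ell_{k+1}\leq2r_k$ of this union. Since $r_{k+1}\leq r_k/100$, all tubes of level greater than $k$ lie within $w_k$ of it. In particular all tubes lie in $B(2\ell_1)$.

For a tube $T$ of level $k$, let $Z_T$ be the union of the earlier tubes of level $k$ and of the $w_{k+1}$-neighborhoods of the tubes of level $k+1$. Then $Z_T$ contains all tubes of level greater than $k$. So, of any two tubes, one is contained in the set $Z$ of the other. Let
$$\theta(x)=\min\big(1,\operatorname{dist}(x,Z_T)/w_{k+1}\big).$$
Cut $T$ into the slabs $ih\leq x_1\leq(i+1)h$, and for $x$ in a slab let $\bar x$ be its mirror image in the middle hyperplane of that slab. Define
$$\gamma_T(x)=\psi_T(x)\min(\theta(x),\theta(\bar x)),\qquad\gamma_k=\sum_{T\text{ of level }k}\gamma_T.$$
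The function $\gamma_T$ vanishes on $Z_T$, off $T$, and on the boundary of each slab. It is $C/w_{k+1}$-Lipschitz, and $\gamma_T(\bar x)=-\gamma_T(x)$. This gives (i) and (ii).

\medskip
\no{\em Claim 1.} For every tube $T$ of level $k$,
$$\frac1{|T|}\int\psi_T\rho\geq\frac{c_k}C-C(\eps_k+\eps_{k+1}).$$

\proof
If $x\in T$ and $\theta(x)=\theta(\bar x)=1$, then $\rho(x)=1+c_k\psi_T(x)$. Indeed, for any other tube $T'$ either $T'\subset Z_T$ or $T\subset Z_{T'}$, and in both cases $\gamma_{T'}(x)=0$. The set $\{\theta<1\}$ is covered by $U_T$ and the $2w_{k+1}$-neighborhoods of the tubes of level $k+1$. Cover $T$ by $C|T|/\ell_{k+1}^d$ balls of radius $\ell_{k+1}$, and apply (\ref{sparse}) at level $k+1$. With (\ref{cross}), this shows that $\rho=1+c_k\psi_T$ on $T$ outside a set of measure $C(\eps_k+\eps_{k+1})|T|$. The claim follows.
\qed

Now let $f$ be as in (iii). Extend it to $\R^d$ by composing with the nearest point projection, and put
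$$A_k=\max\big\{|f(x+\ell_kv)-f(x)|/\ell_k:\ x\in E_k,\ |v|=1\big\}\leq L.$$

\no{\em Claim 2.} For each $k\leq m$ there is a tube $T$ of level $k$ with
$$\frac1{|T|}\int\psi_T\rho\leq C_0L^{d-1}(A_{k+1}-A_k)+C\eps_kL^d,$$
where $C_0>0$ depends only on $d$.

\proof
Some tube $T$ of level $k$ has the endpoints of its axis within $3\eps\ell$ of a pair of points realizing $A_k$. We apply Lemma \ref{stretch} to $T$ and $F=f*\eta_r$. Since $|F-f|\leq Lr$, we have $A\geq A_k-C\eps L$. If $x\in T$ then $x+B(r)\subset E_{k+1}$, so
$$|F(x+\ell_{k+1}v)-F(x)|\leq A_{k+1}\ell_{k+1}$$
for all unit vectors $v$. As $|D^2F|\leq CL/r$ and $\ell_{k+1}=\eps r$, we get $A'\leq A_{k+1}+C\eps L$. So the asserted bound holds with $\Jac F$ in place of $\rho$.

Replacing the components of $F$ by those of $f$ one at a time and integrating by parts, we find
$$\Big|\int\psi_T(\Jac F-\Jac f)\Big|\leq CL^{d-1}\sup|F-f|\int|\nabla\psi_T|\leq C\eps L^d|T|.$$
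Finally, $\lambda\leq\ell_{k+1}=\eps^2h$, so (\ref{wj}) gives $|\int\psi_T(\Jac f-\rho)|\leq C\eps^2|T|$.
\qed

\no{\em Proof of Lemma \ref{ML} concluded.}
Combine the two claims and sum over $k\leq m$. The terms $A_{k+1}-A_k$ telescope to at most $L$, and $\sum\eps_k\leq1$. This proves (iii).
\qed

\no{\em Proof of Theorem \ref{T2}(b).}
Apply Lemma \ref{ML} with $\ell_1=\frac18$ and $\eps_k=(k+100)^{-2}$, moving the origin to the center of $I^d$. Take $c_k=\delta\,\om(w_{k+1})$ with $\delta>0$ small. Since $w_{k+1}\geq((k+101)!)^{-18}$, we have $\sum c_k=\infty$. By (iii) with $\lambda=0$, neither $\rho$ nor any positive multiple of it is the Jacobian of a Lipschitz map. By (i) and concavity,
$$c_k|\gamma_k(x)-\gamma_k(y)|\leq C\delta\,\om(w_{k+1})\min(1,|x-y|/w_{k+1})\leq C\delta\,\om(|x-y|).$$
At most two indices $k$ contribute to $\rho(x)-\rho(y)$. So $\rho/(1-c_1)$ has the required properties if $\delta$ is small enough.
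\qed

\no{\em Proof of Theorem \ref{T1}(b).}
Let $b_j=\min(\frac14,\om((j!)^{-18}))$, so that $\sum b_j=\infty$. Partition the integers $j>200$ into finite intervals $J_1,J_2,\dots$ with $\sum_{j\in J_i}b_j\ra\infty$. For $J_i=\{p,\dots,q\}$, apply Lemma \ref{ML} with $\ell_1=(q!)^{18}$, $m=q-p+1$, and
$$\eps_k=j^{-2},\quad c_k=b_j,\qquad\text{where }j=q+1-k,\ 1\leq k\leq m.$$
For $k>m$ take $c_k=0$ and any admissible $\eps_k$. The level with index $j$ has $\ell_k=(j!)^{18}$, and $\ell_{m+1}=((p-1)!)^{18}$. Translate the resulting functions $\sum c_k\gamma_k$ into disjoint balls, let $\rho$ be $1$ plus their sum, and let $X=X(\rho)$.

Let $Q$ be a cube of side $R\geq1$. The levels with $\ell_k>R$ have $c_k\leq\om(1/R)$, so by (i) they contribute at most $\om(1/R)R^d$ to $|\int_Q(\rho-1)|$. By (ii) and concavity, a level with $\ell_k\leq R$ contributes at most
$$c_k|N_{3w_k}(\partial Q)|\leq C\eps_k^6\ell_k\,\om(1/\ell_k)R^{d-1}\leq Cj^{-12}\om(1/R)R^d.$$
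Each $j$ occurs once, and $1/R\leq\om(1/R)/\om(1)$. So (\ref{count}) gives $\Delta_X(R)=O(\om(1/R))$, with $\nu=1$.

If there were a biLipschitz bijection $X\ra\Z^d$, Lemma \ref{weak} would provide $f$, $L$ and $\lambda$ independent of $R$. Then (iii) would give $\sum_{j\in J_i}b_j\leq CL^d$ for all large $i$, a contradiction.
\qed

\no{\em Proof of Theorem \ref{T3}(b).}
For each $m\geq1$ apply Lemma \ref{ML} with $\ell_1=(200m)^{10m}$, and with $\eps_k=1/(200m)$, $c_k=\frac14$ for $k\leq m$. For $k>m$ take $c_k=0$ and any admissible $\eps_k$. Then $\ell_{m+1}=(200m)^m$. Translate $\sum c_k\gamma_k$ by $10\ell_1e_1$; the translated balls are disjoint. Define $\rho$ and $X=X(\rho)$ as before.

Suppose that $L_g(R)=o((\log R/\log\log R)^{1/d})$, and apply Lemma \ref{weak} with $R=12\ell_1$. We get $L=o(m^{1/d})$, and so $\lambda\leq\ell_{m+1}$ for large $m$. Then (iii) gives $m/4\leq CL^d=o(m)$, which is absurd.
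\qed

\section{Construction of $C^1$ maps with a given Jacobian}

We use Moser's observation \cite{Moser}: if $\partial_t\si_t+\dv(\si_tV_t)=0$, then the flow of $V_t$ pushes the initial density to $\si_t$. The next lemma will let us solve the divergence equation while keeping one prescribed linear combination of the first derivatives small. The norm of a measure is its total variation.

\begin{lemma}
\label{kernel}
For every real $d\times d$ matrix $M$ there are a probability measure $\beta$ and an $\R^d$-valued measure ${\bf k}$, both supported in $B(d)$, such that
$$\dv{\bf k}=\delta_0-\beta,\qquad\|{\bf k}\|+\|\nabla\beta\|\leq C,\qquad\|\dv(M{\bf k})\|\leq C|M|.$$
\end{lemma}

\proof
Fix a smooth radial probability density $b$ supported in the unit disc of $\C$, and let $m(r)$ be its integral over the disc of radius $r$. The function $\phi(\zeta)=(1-m(|\zeta|))/(2\pi\zeta)$, where $\zeta=s+it$, is integrable, is supported in the unit disc, and satisfies $(\partial_s+i\partial_t)\phi=\delta_0-b$.

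By Schur's theorem, $\C^d$ has an orthonormal basis $v_1,\dots,v_d$ with $Mv_j=\sum_{l\leq j}t_{lj}v_l$ and $|t_{lj}|\leq|M|$. Let $\partial_{v}=\partial_{\operatorname{Re}v}+i\partial_{\operatorname{Im}v}$. Let $\mu_j$ and $\phi_j$ be the images of the measures $b\,ds\,dt$ and $\phi\,ds\,dt$ under the map
$$s+it\mapsto s\operatorname{Re}v_j+t\operatorname{Im}v_j.$$
These measures are supported in $B(1)$, and
$$\partial_{v_j}\phi_j=\delta_0-\mu_j,\qquad\|\phi_j\|+\|\partial_{v_j}\mu_j\|\leq C.$$
This remains true when $\operatorname{Re}v_j$ and $\operatorname{Im}v_j$ are linearly dependent. Put $\beta_0=\delta_0$, $\beta_j=\mu_1*\dots*\mu_j$, and
$$\beta=\beta_d,\qquad{\bf k}=\operatorname{Re}\sum_jv_j\,(\phi_j*\beta_{j-1}).$$
Then $\dv{\bf k}=\sum_j(\beta_{j-1}-\beta_j)=\delta_0-\beta$. All the $\partial_{v_j}\beta$ have bounded norm, hence so does $\nabla\beta$. Finally,
$$\dv(M{\bf k})=\operatorname{Re}\sum_{l\leq j}t_{lj}\,\partial_{v_l}(\phi_j*\beta_{j-1}).$$
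If $l=j$ we let the derivative fall on $\phi_j$, and if $l<j$ on the factor $\mu_l$ of $\beta_{j-1}$. In both cases we get a measure of bounded norm.
\qed

Fix $\Lambda\geq1$. A pair $(\si,\si^+)$ of smooth functions $\R^d\ra[1/\Lambda,\Lambda]$ is an {\em $(r,K,c)$-step} if $K\geq4$, $\si=\si^+*\eta_r$, and
$$|\si^+(x)-\si^+(y)|\leq c\ \text{ for }|x-y|\leq r,\qquad|D^j\si^+|\leq c(K/r)^j\ \text{ for }j=1,2.$$
From now on $\|\cdot\|$ is the Hilbert--Schmidt norm of a matrix, and we use it to measure Lipschitz constants of matrix valued maps.

\begin{lemma}
\label{step}
Let $(\si,\si^+)$ be an $(r,K,c)$-step, with $cK$ small enough in terms of $d$ and $\Lambda$. Let $\Phi:\R^d\ra\R^d$ be smooth, with $\|D\Phi-I\|\leq a\leq1$ and $\Lip(D\Phi)\leq b/r$. Then there is a diffeomorphism $\varphi$ pushing $\si^+$ to $\si$, with $|\varphi-\id|\leq Ccr$, such that $\Phi^+=\Phi\circ\varphi$ satisfies
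\begin{align*}
\|D\Phi^+-I\|^2&\leq a^2+C(ac+bcK+c^2K^2),\\
\Lip(D\Phi^+)&\leq(b/2+CcK)\,K/r.
\end{align*}
\end{lemma}

\proof
By scaling we may assume $r=1$. Put $q=\si^+-\si$ and
$$w(x)=\int_0^1\!\!\int\si^+(x-ty)\,\eta(y)\,y\,dy\,dt.$$
Then $\dv w=q$. Since $\int\eta(y)y\,dy=0$, we have $|w|\leq c$; also $|q|\leq c$. Let $\{\chi_z\}_{z\in\Z^d}$ be a partition of unity by translates of one smooth compactly supported function. Put
$$w_z=\chi_zw,\qquad q_z=\dv w_z=\chi_zq+\nabla\chi_z\cdot w.$$
Then $|D^jw_z|+|D^jq_z|\leq CcK^j$ for $j=0,1,2$.

The matrix function $H=(D\Phi-I)^TD\Phi$ satisfies $|H|\leq Ca$ and $\Lip(H)\leq Cb$. Let $\beta_z,{\bf k}_z$ be given by Lemma \ref{kernel} for $M=H(z)$, and define
$$u_z={\bf k}_z*q_z+\beta_z*w_z,\qquad u=\sum_zu_z.$$
Then $u_z$ is supported in $z+B(C)$ and $\dv u_z=q_z$. So $\dv u=q$, and $|D^ju|\leq CcK^j$ for $j=0,1,2$. Moreover
$$|\tr(H(z)Du_z)|=|\dv(H(z)u_z)|\leq Cac,$$
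as we see by putting the derivative on ${\bf k}_z$ and on $\beta_z$. Consequently
\begin{equation}
\label{orth}
|\tr(H(y)Du(x))|\leq C(ac+bcK)\qquad\text{whenever }|x-y|\leq1.
\end{equation}

Let $\si_t=\si^+-tq$ and $V_t=u/\si_t$ for $0\leq t\leq1$. The flow $\varphi_t$ of $V_t$ pushes $\si^+$ to $\si_t$, and we take $\varphi=\varphi_1$. We have $|D^jV_t|\leq CcK^j$ for $j=0,1,2$, and $DV_t=Du/\si^++O(c^2K)$. As $cK$ is small, the variational equations give
$$|\varphi_t-\id|\leq Cc,\qquad|D\varphi_t-I|\leq CcK,\qquad|D^2\varphi_t|\leq CcK^2.$$
Therefore
$$Y:=D\varphi(x)-I=\int_0^1DV_t(\varphi_t(x))D\varphi_t(x)\,dt=\frac{Du(x)}{\si^+(x)}+O(c^2K^2).$$
With $G=D\Phi(\varphi(x))$ we have $D\Phi^+(x)-I=(G-I)+GY$, so
$$\|D\Phi^+(x)-I\|^2=\|G-I\|^2+2\tr\big(H(\varphi(x))Y\big)+\|GY\|^2.$$
The first assertion now follows from (\ref{orth}). For the second, the chain rule gives
$$\Lip(D\Phi^+)\leq b(1+CcK)^2+CcK^2\leq2b+CcK^2,$$
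and $K\geq4$.
\qed

\begin{lemma}
\label{chain}
For $i=1,\dots,m$ let $(\si_{i-1},\si_i)$ be an $(r_{i-1},K_i,c_i)$-step, where $r_i=r_{i-1}/K_i$. Suppose that
$$\vartheta=\sum c_i+\Big(\sum c_i^2K_i^2\Big)^{1/2}$$
is small enough in terms of $d$ and $\Lambda$. Then there is a diffeomorphism $\Phi$ pushing $\si_m$ to $\si_0$, with $\|D\Phi-I\|\leq C\vartheta$ and $|\Phi-\id|\leq C\vartheta r_0$.
\end{lemma}

\proof
Define numbers $a_i,b_i\geq0$ by $a_0=b_0=0$ and
$$b_i=b_{i-1}/2+Cc_iK_i,\qquad a_i^2=a_{i-1}^2+C(a_{i-1}c_i+b_{i-1}c_iK_i+c_i^2K_i^2),$$
with the constant of Lemma \ref{step}. The first recursion gives $\sum b_i^2\leq C\vartheta^2$. The $a_i$ increase, so the second recursion and the Cauchy--Schwarz inequality give $a_m^2\leq Ca_m\vartheta+C\vartheta^2$. Thus $a_m\leq C\vartheta\leq1$. We may therefore apply Lemma \ref{step} $m$ times, starting from the identity map.
\qed

\no{\em Proof of Theorem \ref{T2}(a).}
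Here constants may depend on $\rho$. Extend $\rho$ to $\R^d$ by composing with the nearest point projection. Let $r_n=(n!)^{-1/3}$ and
$$\si_n=\lim_{N\ra\infty}\rho*\eta_{r_n}*\eta_{r_{n+1}}*\dots*\eta_{r_N}.$$
Since $\sum r_n<\infty$, the limit is uniform, and $\si_n\ra\rho$ uniformly. Each $\si_n$ has the same bounds and the same modulus as $\rho$. From $\si_n=\si_{n+1}*\eta_{r_n}$ we get $|D^j\si_n|\leq C\om(r_n)r_n^{-j}$ for $j=1,2$. Thus for $n\geq64$ the pair $(\si_{n-1},\si_n)$ is an $(r_{n-1},n^{1/3},c_n)$-step, with $c_n=C\om(r_{n-1})$.

The sequence $c_n$ is monotone and summable, so $c_n=O(1/n)$ and $c_n^2n^{2/3}=O(n^{-4/3})$. For the steps with $2^i<n\leq2^{i+1}$, the number $\vartheta$ of Lemma \ref{chain} is therefore
$$\vartheta_i=\sum_{2^i<n\leq2^{i+1}}c_n+O(2^{-i/6}),$$
and $\sum\vartheta_i<\infty$. For large $i$ we obtain diffeomorphisms $\Phi_i$ pushing $\si_{2^{i+1}}$ to $\si_{2^i}$, with $|\Phi_i^{-1}-\id|+|D\Phi_i^{-1}-I|\leq C\vartheta_i$.

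Fix a large $i_0$ and put $\si=\si_{2^{i_0}}$. The maps $\Phi_i^{-1}\circ\dots\circ\Phi_{i_0}^{-1}$ converge uniformly, together with their first derivatives, to a map $\Psi$ with $|D\Psi-I|\leq\frac12$. So $\Psi$ is a $C^1$ diffeomorphism, and $\rho(\Psi)\Jac\Psi=\si$. The map $G(x)=(\int_0^{x_1}\si(t,x')\,dt,\,x')$ is a smooth diffeomorphism with Jacobian $\si$. We take $f=G\circ\Psi^{-1}$.
\qed

\no{\em Proof of Theorem \ref{T1}(a).}
Here constants may depend on $X$. Let $\mu=\nu^{-1}\sum_{x\in X}\delta_x$. Tiling $\R^d$ by cubes of side $s\leq r$, we see that
$$|\mu*\eta_r-1|\leq C(\Delta_X(s)+s/r).$$
Take $r_n=(n!)^{1/3}$ and $s_n=\lfloor n/4\rfloor!$, so that $r_n\geq s_n^{4/3}$. Then
$$|\mu*\eta_{r_n}-1|\leq\eps_n:=C\big(\Delta_X(s_n)+s_n^{-1/3}\big).$$
The sequence $\eps_n$ is summable. It is also nonincreasing, since $\Delta_X(ks)\leq\Delta_X(s)$ for positive integers $k$. Hence $\eps_n=O(1/n)$.

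Fix a large $n_0$, and for $n\geq n_0$ put $\si_n=\mu*\eta_{r_{n_0}}*\dots*\eta_{r_n}$. Then $|\si_n-1|\leq\eps_n\leq\frac12$, and for $n>n_0$ we have $|D^j\si_n|\leq C\eps_{n-1}r_n^{-j}$, $j=1,2$. So $(\si_{n+1},\si_n)$ is an $(r_{n+1},(n+1)^{1/3},C\eps_{n-1})$-step.

Apply Lemma \ref{chain} to the sequence $\si_N,\si_{N-1},\dots,\si_{n_0+1}$. Its $\vartheta$ tends to $0$ as $n_0\ra\infty$, uniformly in $N$. So if $n_0$ is large, there are diffeomorphisms $\Phi_N$ pushing $\si_{n_0+1}$ to $\si_N$, with $\|D\Phi_N-I\|\leq\frac12$. A subsequence of the maps $\Phi_N-\Phi_N(0)$ converges locally uniformly to a biLipschitz homeomorphism $f$. Since $\si_N\ra1$ uniformly, $f$ pushes $\si_{n_0+1}$ to $1$. Now apply Lemma \ref{match} to $\nu^{1/d}f$, with $\kappa=\eta_{r_{n_0}}*\eta_{r_{n_0+1}}$.
\qed

\section{Construction of homeomorphisms for bounded densities}

We will deduce Theorem \ref{T3}(a) from its continuous counterpart.

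\begin{theorem}
\label{T4}
For every Borel function $\rho:\R^d\ra[1/\Lambda,\Lambda]$ there is a homeomorphism $f$ of $\R^d$ which fixes $0$ and pushes $\rho$ to $1$, such that $f$ and $f^{-1}$ are $\om_{72}$-homogeneous.
\end{theorem}

We use two elementary facts: $\om_\alpha(s)\leq C\om_\alpha(t)$ for $s\leq t$, and $\om_\alpha(C\om_\beta(t))\leq C'\om_{\alpha+\beta}(t)$. By the second, exponents add under composition. This applies both to moduli of continuity and to homogeneous maps fixing $0$. Put
$$A=\{1\leq|x|<2\},\qquad A^*=\{\tfrac34<|x|<\tfrac52\}.$$

\begin{lemma}
\label{local}
Let $\si,\si':\R^d\ra[1/\Lambda,\Lambda]$ be Borel functions which agree off $A$ and have the same integral over $A$. Then there is a homeomorphism $h$ of $\R^d$, equal to the identity off $A^*$, which pushes $\si$ to $\si'$, and such that $h$ and $h^{-1}$ have modulus of continuity $C\om_{36}$.
\end{lemma}

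\no{\em Proof of Lemma \ref{local}.}
We may assume that $\si=\si'=1$ off $B(3)$. Write $x=(y,z)\in\R^{d-1}\times\R$. Let $\tau_0$ be an integer, large in terms of $d$ and $\Lambda$. For $\tau\geq\tau_0$ and a function $\psi$ on $\R^d$, put
$$a=e^{-\tau},\qquad b=\tau^{16}e^{-\tau},\qquad\psi^\tau(y,z)=a^{1-d}b^{-1}\psi(y/a,z/b).$$
Let ${\cal P}$ consist of the functions $y_i\eta$, $1\leq i\leq d-1$, and their first partial derivatives. Each $\psi\in{\cal P}$ satisfies $\int\psi(y,z)\,dy=0$ for every $z$.

\medskip
\no{\em Claim 1.} There is a function $s:\R\ra\R^{d-1}$ with $|s|\leq\frac1{100}$ and $\Lip(s)\leq1$ such that the shear $S(y,z)=(y+s(z),z)$ satisfies
$$|(\si\circ S)*\psi^\tau|+|(\si'\circ S)*\psi^\tau|\leq C\tau^{-4}$$
everywhere, for all $\psi\in{\cal P}$ and $\tau\geq\tau_0$.

\smallskip
\proof
Let $\chi:\R\ra[0,1]$ be $2$-Lipschitz, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ off $[-1,1]$. Let $\xi_{jm}$ be independent random vectors, uniformly distributed in $[0,1]^{d-1}$, and put
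$$s(z)=\sum_{j\geq\tau_0}j^4e^{-j}\sum_{m\in\Z}\xi_{jm}\,\chi(j^{-6}e^jz-m).$$
The $j$-th term has Lipschitz constant at most $Cj^{-2}$. So the bounds on $s$ always hold if $\tau_0$ is large.

Fix $\psi\in{\cal P}$, an integer $j\geq\tau_0$, a number $\tau\in[j,j+1]$, and a point $x_0=(y_0,z_0)$. The random variable $W=(\si\circ S)*\psi^\tau(x_0)$ equals $\int G(z,s(z))\,dz$, where
$$G(z,v)=\int\si(y,z)\,\psi^\tau(y_0+v-y,z_0-z)\,dy.$$
We have $|G|\leq C/b$, and $G=0$ unless $|z-z_0|\leq b$. The function $\psi^\tau(\cdot,z_0-z)$ has integral zero, has $L^1$ norm at most $C/b$, and is supported in a ball of radius $a$. Its convolution with the uniform distribution on a cube of side $j^4e^{-j}\geq j^4a$ therefore has $L^1$ norm at most $Cj^{-4}/b$. So the mean of $G(z,\cdot)$ over any such cube is $O(j^{-4}/b)$.

Condition on all $\xi_{im}$ with $i\neq j$. For each $z$ there is an $m$ with $\chi(j^{-6}e^jz-m)=1$. Given all the variables except this $\xi_{jm}$, the vector $s(z)$ is uniformly distributed in a cube of side $j^4e^{-j}$. Hence the conditional mean of $W$ is $O(j^{-4})$.

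Now $W$ depends on at most $Cj^{10}$ of the $\xi_{jm}$, and changing one of them changes $W$ by at most $Cj^{-10}$. By McDiarmid's inequality \cite{McDiarmid}, a function of $n$ independent variables, each of which affects it by at most $\delta$, deviates from its mean by more than $t$ with probability at most $2\exp(-2t^2/(n\delta^2))$. Taking $t=j^{-4}$, we get
$$\operatorname{Prob}\big(|W|>Cj^{-4}\big)\leq2e^{-j^2/C}.$$

For every choice of $s$, the quantity $W$ vanishes when $|x_0|>4$, and is $Ce^j$-Lipschitz in $(x_0,\tau)$. So it is enough to bound $W$ on an $e^{-2j}$-net of $B(4)\times[j,j+1]$, which has at most $Ce^{2(d+1)j}$ points. The same applies to $\si'$. The total probability of failure is at most $C\sum_{j\geq\tau_0}e^{2(d+1)j-j^2/C}$, which is less than $1$ if $\tau_0$ is large.
\qed

Fix such a shear. It preserves volume and is biLipschitz with constant $2$. Put $\tilde\si=\si\circ S$ and $\si_\tau=\tilde\si*\eta^\tau$. Define a vector field $V=(V^y,V^z)$, depending on $\tau$, by
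$$V^y=-\frac{a}{\si_\tau}\,\tilde\si*(y\eta)^\tau,\qquad V^z=-\Big(1-\frac{16}\tau\Big)\frac b{\si_\tau}\,\tilde\si*(z\eta)^\tau.$$
Differentiating $\eta^\tau$ in $\tau$ shows that $\partial_\tau\si_\tau+\dv(\si_\tau V)=0$. So the flow $\Psi_\tau$ of $V$, started at time $\tau_0$, pushes $\si_{\tau_0}$ to $\si_\tau$. Since $|V|\leq Cb$, we may assume that $\Psi_\tau$ moves points by at most $\frac1{100}$, and also that $b\leq\frac1{100}$.

\medskip
\no{\em Claim 2.} As $\tau\ra\infty$, the maps $\Psi_\tau$ converge uniformly to a homeomorphism $\Psi$ which pushes $\si_{\tau_0}$ to $\tilde\si$. Both $\Psi$ and $\Psi^{-1}$ have modulus of continuity $C\om_{18}$.

\smallskip
\proof
We have $|\partial_y\si_\tau|\leq C/a$ and $|\partial_z\si_\tau|\leq C/b$. Together with Claim 1, this gives
$$|\partial_yV^y|\leq C\tau^{-4},\qquad|\partial_zV^y|\leq C\tau^{-20},\qquad|\partial_yV^z|\leq C\tau^{16}.$$
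The remaining entry $\partial_zV^z$ is not small, but along a trajectory we have
$$\frac d{d\tau}\log\si_\tau=-\dv V=-\partial_zV^z+O(\tau^{-4}).$$
Let $(P,Q)\in\R^{d-1}\times\R$ be a tangent vector carried by the flow, and let $\tilde Q=\si_\tau Q$, with $\si_\tau$ evaluated along the trajectory. The term $\partial_zV^z$ cancels in the equation for $\tilde Q$, and we get
$$|P'|\leq C\big(\tau^{-4}|P|+\tau^{-20}|\tilde Q|\big),\qquad|\tilde Q'|\leq C\big(\tau^{16}|P|+\tau^{-4}|\tilde Q|\big).$$
Hence $N=|P|+\tau^{-18}|\tilde Q|$ satisfies
$$-(18\tau^{-1}+C\tau^{-2})N\leq N'\leq C\tau^{-2}N.$$
Thus $C^{-1}\tau^{-18}N(\tau_0)\leq N(\tau)\leq CN(\tau_0)$. Since $N/C\leq|(P,Q)|\leq C\tau^{18}N$, the map $\Psi_\tau$ is $C\tau^{18}$-biLipschitz.

The bound $|V|\leq Cb$ gives a uniform limit $\Psi$, with $|\Psi-\Psi_\tau|\leq C\tau^{16}e^{-\tau}$. As $\si_\tau\ra\tilde\si$ in $L^1_{\rm loc}$, the map $\Psi$ pushes $\si_{\tau_0}$ to $\tilde\si$.

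Given $x\neq x'$, put $t=|x-x'|$ and $t'=|\Psi(x)-\Psi(x')|$. Take $\tau=\tau_1+2\log(e+1/t)$, where $\tau_1\geq\tau_0$ is a large constant. Then $\tau^{16}e^{-\tau}$ is negligible compared with $t\tau^{-18}$, and so
$$C^{-1}t\log^{-18}(e+1/t)\leq t'\leq Ct\log^{18}(e+1/t).$$
Being continuous, injective and at bounded distance from the identity, $\Psi$ is a homeomorphism. The upper bound implies $\log(e+1/t)\leq C\log(e+1/t')$, and then the lower bound gives $t\leq C\om_{18}(t')$.
\qed

\no{\em Proof of Lemma \ref{local} concluded.}
Construct $\si'_\tau$, $V'$ and $\Psi'$ from $\si'$ in the same way, using the same shear. Off $N_{1/50}(A)$ we have $\si_\tau=\si'_\tau$ and $V=V'$. The function $q=\si_{\tau_0}-\si'_{\tau_0}$ has integral zero, and its support is a compact subset of the connected shell $\Omega=\{0.9<|x|<2.1\}$. The $C^1$ norms of $\si_{\tau_0}$ and $\si'_{\tau_0}$ are at most $C$.

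By Bogovski\u{\i}'s theorem \cite[Theorem III.3.3]{Galdi}, there is $u\in C_c^\infty(\Omega,\R^d)$ with $\dv u=q$ and $\|u\|_{W^{2,2d}}\leq C\|q\|_{W^{1,2d}}$. In particular $\|u\|_{C^1}\leq C$. The time one map $\varphi$ of the field $u/(\si_{\tau_0}-tq)$ is $C$-biLipschitz, is the identity off $\Omega$, and pushes $\si_{\tau_0}$ to $\si'_{\tau_0}$. Put
$$h=S\circ\Psi'\circ\varphi\circ\Psi^{-1}\circ S^{-1}.$$
This map pushes $\si$ to $\si'$, and by Claim 2 both $h$ and $h^{-1}$ have modulus $C\om_{36}$. If $x\notin A^*$, then $p=\Psi^{-1}(S^{-1}(x))$ is at distance at least $0.23$ from $A$. So $\varphi(p)=p$, and the trajectory of $p$ stays in the region where $V=V'$. Hence $\Psi'(p)=\Psi(p)$ and $h(x)=x$.
\qed

\no{\em Proof of Theorem \ref{T4}.}
Define $\theta(r)$ by $|B(\theta(r))|=\int_{B(r)}\rho$. Both $\theta(r)/r$ and $\theta'(r)$ are bounded above and away from zero, so the map $x\mapsto\theta(|x|)x/|x|$ is biLipschitz. It pushes $\rho$ to a density $\rho_1$, bounded above and away from zero, which has mean $1$ on each of the shells $2^kA$, $k\in\Z$.

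Let $\rho_2$ equal $1$ on the shells with $k$ even, and $\rho_1$ on the others. The sets $2^kA^*$ with $k$ even are disjoint. Applying a rescaled copy of Lemma \ref{local} in each of them, we get a homeomorphism $h$ which fixes $0$ and pushes $\rho_1$ to $\rho_2$.

A segment in $B(R)$ can be cut into at most three pieces, each of which either has both endpoints fixed by $h$, or lies in the closure of a single set $2^kA^*$ with $2^k\leq2R$. It follows that $h$ and $h^{-1}$ are $\om_{36}$-homogeneous. The odd shells give in the same way a map pushing $\rho_2$ to $1$. Let $f$ be the composition of the three maps.
\qed

\no{\em Proof of Theorem \ref{T3}(a).}
Here constants may depend on $X$. Let $\kappa$ be the uniform probability density on a ball about $0$, so large that $\rho=\sum_{x\in X}\kappa(\cdot-x)$ is bounded away from zero. As $X$ is separated, $\rho$ is also bounded above. Let $f$ be given by Theorem \ref{T4}, and $g$ by Lemma \ref{match}. For $R\geq1$, the homogeneity of $f$ and $f^{-1}$ shows that $|g-f|$ on $X\cap B(R)$, and $|g^{-1}-f^{-1}|$ on $\Z^d\cap B(R)$, are at most $CR\,\om_{72}(1/R)$. For distinct points $x,y$ of either net, this is at most $CR\,\om_{72}(|x-y|/R)$. The balls with $R<1$ contain only finitely many pairs of points. So $g$ and $g^{-1}$ are $\om_{72}$-homogeneous.
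\qed

\end{document}
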